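# Smooth projective varieties with a Frobenius lift are toric fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Achinger, Witaszek and Zdanowicz in every dimension and every characteristic $p>0$: a smooth projective variety that lifts modulo $p^2$ together with its Frobenius has a finite étale cover which is a toric fibration over an ordinary abelian variety. The Occhetta–Wiśniewski conjecture on smooth images of toric varieties follows. We also determine which cones over simply connected smooth varieties have a graded lift carrying a perfectoid tower.

## Introduction

Let $k$ be algebraically closed of characteristic $p>0$. A $k$-scheme is *$F$-liftable* if it lifts flatly to $W_2(k)$ together with its Frobenius. Hayashi [Ha] constructs Frobenius lifts on rings of invariants and obtains perfectoid towers from them through Ishizuka's construction [Is]. Conversely, Yamaguchi [Ya] shows that a perfectoid tower over a graded ring forces $F$-liftability. This raises the question of which varieties have Frobenius lifts at all.

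Toric varieties and ordinary abelian varieties do. Achinger, Witaszek and Zdanowicz conjectured that all smooth projective examples are built from these [AWZ1, Conjecture 1]. The principal known cases are:

- $K_X$ numerically trivial (Mehta–Srinivas [MS]), and its logarithmic version [AWZ1];
- homogeneous spaces [AWZ1], following [BTLM];
- surfaces, and the Fano threefolds of the Mori–Mukai list [AWZ2];
- varieties with nef tangent bundle (Kanemitsu–Watanabe [KW]).

Kawakami and Sarkar [KS] treat pairs $(\mathbb P^n,D)$. To my knowledge the conjecture was open even for Fano varieties of Picard rank one. We prove it in general.

**Theorem A.** *Let $X$ be an $F$-liftable smooth projective variety over $k$. There is a finite étale Galois cover $Y\to X$ with $Y\cong P\times^T Z$, where $T$ is a torus, $P$ is a $T$-torsor over an ordinary abelian variety, and $Z$ is a smooth projective toric variety for $T$.*

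*If $(X,D)$ is an $F$-liftable normal crossing pair, this structure can be chosen so that the preimage of $D$ lies in the toric boundary.*

**Corollary B.** *A smooth projective variety over $k$ that is simply connected or Fano is $F$-liftable if and only if it is toric.*

**Corollary C** (Occhetta–Wiśniewski conjecture). *A smooth complex projective variety admitting a surjective morphism from a complete toric variety is toric.*

The case of Picard rank one is the theorem of [OW].

**Corollary D.** *Let $X$ be a simply connected smooth projective variety over $k$, let $H$ be ample, and let $\bar R$ be the completion of $\bigoplus_m H^0(X,mH)$ at the vertex. The following are equivalent.*

1. *$X$ is toric.*
2. *$\bar R$ is $F$-liftable.*
3. *$\bar R\cong R/pR$, where $R$ is a $p$-torsion-free quotient of $W(k)[[x_1,\dots,x_m]]$ by weighted homogeneous polynomials, and $(R,(p))$ admits a perfectoid tower.*

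Toric cones are rings of invariants of diagonalizable groups, so for these cones Corollary D is a converse to Hayashi's construction.

**Outline.** Sections 2–5 show that, after an étale cover, minimal free rational curves sweep out a fibration in projective spaces. Restricting Frobenius-fixed forms to rational curves is an idea from [AWZ1, §6]. The main difficulty is inseparability. We overcome it by comparing $p$-torsion and $p$-cotorsion in a Picard group with $H^0$ and $H^1$ of the cotangent bundle on a curve. Section 6 constructs a $\mathbb G_m$-action along the fibres, and Section 7 inducts on the dimension.

A *cover* means a connected finite étale cover. We use purity of the branch locus freely. For free curves and bend-and-break see [Ko, Ch. II].

## 1. Splittings

### 1.1. $p$-linear maps

A $p$-linear endomorphism $\xi$ of a vector bundle is *unit* if its linearization is bijective. We use three standard facts.

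- **(P1)** The solutions of $\xi x-x=c$ form an affine étale scheme over the base. If $\xi$ is unit, this scheme is finite, and the bundle has a fixed basis étale locally.
- **(P2)** On a connected base, $\mathbb F_p$-independent fixed sections are linearly independent at every point.
- **(P3)** On a finite-dimensional space over an algebraically closed field, $\xi-1$ is surjective, and an injective $\xi$ has a fixed basis.

### 1.2. The operators $\xi$, $\tau$, $\sigma$

Consider a smooth variety or a function field over a perfect field. Write $\Omega=\Omega^1$, and let $C$ be the Cartier operator. A *splitting* is a $p$-linear map $\xi:\Omega\to\Omega$ with $d\xi=0$ and $C\xi=\mathrm{id}$. Thus
$$\xi(da)=a^{p-1}da+d\delta(a),$$
with $\delta(a)$ determined up to $p$-th powers.

A Frobenius lift $\widetilde{\mathrm{Fr}}$ gives the splitting $d\widetilde{\mathrm{Fr}}/p$ [DI], and this is all we use. Splittings extend along étale maps and extensions of the perfect ground field. By Cartier's theorem, closed forms fixed by $C$ are Zariski locally of the form $\operatorname{dlog}u$. In particular this holds for $\xi$-fixed forms.

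Extend $\xi$ multiplicatively. Define $\tau:\Omega^j\to\Omega^j$ by $\tau(\eta)\wedge\theta=C(\eta\wedge\xi\theta)$ for $\theta$ of complementary degree. Write $\sigma$ for $\tau$ on functions. These maps are $p^{-1}$-linear, and
$$\sigma(1)=1,\qquad \tau(a\,\xi\eta)=\sigma(a)\eta,\qquad \tau\eta=C\eta\ \text{ if } d\eta=0. \tag{1}$$
In particular $\sigma$ is a Frobenius splitting.

In coordinates, $\sigma(a)\,dz=C(a\det\xi\,dz)$. Hence $\Delta=\operatorname{div}(\det\xi)\in|(1-p)K_X|$ has coefficients at most $p-1$. Moreover $\sigma^e$ factors through multiplication by $(\det\xi)^{1+p+\dots+p^{e-1}}$. So for a component $D=\{t=0\}$ of $\Delta$, with local ring $\mathcal O_D$ at its generic point, and any $\nu$,
$$\sigma^e(t^{-\nu}\mathcal O_D)\subset\mathcal O_D\quad\text{for } e\gg0. \tag{2}$$

### 1.3. Subfields

Let $K/\kappa$ be a regular extension of function fields over $k$, and let $\xi$ be a splitting of $K$ preserving $\Omega_\kappa$. It induces a splitting of $K_\infty=K\otimes_\kappa\kappa_{\rm perf}$ over $\kappa_{\rm perf}$, with operators $\sigma_\infty,\tau_\infty$. We have
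$$\sigma(\kappa)\subset\kappa,\qquad \sigma(a)=\sigma(\sigma_\infty(a)^p)\quad(a\in K). \tag{3}$$

To see this, take a $p$-basis $b$ of $\kappa$ and extend it to a $p$-basis $(b,y)$ of $K$. In the logarithmic basis, $\det\xi=h_bh_y$ with $h_b\in\kappa$. Now $\sigma_\infty(a)^p$ is the constant term of $h_ya$ in $K=\bigoplus\kappa K^py^\alpha$, and $\sigma(a)^p$ is the constant term of $h_b\,\sigma_\infty(a)^p$ in $\kappa K^p=\bigoplus K^pb^\beta$. Since $\sigma_\infty(c)^p=c$ for $c\in\kappa K^p$, (3) follows.

### 1.4. Compatible valuations

For a divisorial valuation $v$ of $K/k$, let $\Omega_v^{\log}$ be the $\mathcal O_v$-span of $\operatorname{dlog}K^*$. Call $v$ *compatible* if $\xi$ preserves $\Omega_v^{\log}$. In that case $\xi$ is unit on this lattice. Otherwise $\xi$ would send a logarithmic volume form $\omega$ to a regular form, and $\omega=C\xi\omega$ would be regular. A prime divisor is compatible if its valuation is.

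**Lemma 1.** *Let $X$ be smooth and projective with a splitting, and let $D$ be a prime divisor. There is $g_D\in\mathcal O(X\setminus D)$ such that, for every local equation $t$ of $D$,*
$$\xi(\operatorname{dlog}t)-\operatorname{dlog}t-dg_D$$
*is locally the differential of a regular function. The form $dg_D$ is unique. If $g_D$ is constant, then $D$ is compatible.*

*Proof.* Let $B^1$ be the sheaf of exact forms. Since $\mathrm{Fr}_*\mathcal O=\mathcal O\oplus B^1$, counting dimensions gives $H^i(X,B^1)=0$ for all $i$. The forms $\xi(\operatorname{dlog}t_i)-\operatorname{dlog}t_i$ differ by a cocycle in $B^1$. Correct them to glue. The result is a section of $B^1$ on $X\setminus D$, and the decomposition writes it as $dg_D$. ∎

We also need valuations over a valued field. Let $\ell$ be algebraically closed with a nonarchimedean absolute value, and let $L/\ell$ be a function field of dimension $r$. Tildes denote reduction. An extension of $|\cdot|$ to $L$ is *of maximal type* if $\tilde L/\tilde\ell$ has transcendence degree $r$.

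In that case choose units $y_1,\dots,y_r$ reducing to a $p$-basis of $\tilde L$. For each power $q$ of $p$, the decomposition $L=\bigoplus_{0\le\alpha_i<q}L^qy^\alpha$ is orthogonal. Norm $\Omega_{L/\ell}$ by making the $\operatorname{dlog}y_i$ orthonormal. Its unit ball is spanned by $\operatorname{dlog}L^*$ and reduces to $\Omega_{\tilde L/\tilde\ell}$.

Call the absolute value *compatible* with a splitting $\xi$ if $\xi$ preserves this ball. Then $\xi$ reduces to a splitting of $\tilde L$, the operator $\tau$ commutes with reduction, and
$$|\xi\eta|=|\eta|^p,\qquad |\tau\eta|\le|\eta|^{1/p}. \tag{4}$$

## 2. Minimal rational curves

In Sections 2–6, $X$ is smooth and projective of dimension $n$, with function field $K$ and a splitting $\xi$ such that $\Delta\ne0$. Put $U=X\setminus\Delta$ and fix an ample $H$.

**Lemma 2.** *Every rational curve meeting $U$ is free. If a prime divisor $D$ has a dense set of points lying on non-free rational curves, then $D$ is compatible.*

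*Proof.* For $f:\mathbb P^1\to X$, let $E_a=\mathcal O(a)^c\subset f^*\Omega$ be the part of maximal degree. If $f$ meets $U$, then $\mathrm{Fr}^*f^*\Omega\to f^*\Omega$ is injective. So $pa\le a$ and $f$ is free.

Suppose $a>0$, and let $I$ be the ideal of the graph in $\mathbb P^1\times X$. Then $\xi$ induces a $p$-linear map $f^*\Omega\to \mathrm{pr}_X^*\Omega\otimes\mathcal O/I^p$ of bundles on $\mathbb P^1$. The target has graded pieces $\operatorname{Sym}^m(f^*\Omega)\otimes f^*\Omega$ with $m<p$. Comparing degrees, $E_a$ maps into $\operatorname{Sym}^{p-1}E_a\otimes E_a$.

Let the curve pass through a smooth point $x$ of $\operatorname{Supp}\Delta$ lying on $D=\{t=0\}$. Near $x$, $\det\xi$ is a unit times $t^b$ with $b\le p-1$. By the preceding paragraph it vanishes to order at least $c(p-1)$. So $c=1$, and its leading term shows that the fibre of $E_a$ is spanned by $dt$. Therefore
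$$\xi(dt)\in k\,t^{p-1}dt+\mathfrak m_x^p\Omega.$$
This holds at a dense set of $x\in D$, so $\xi(dt)\in t^{p-1}\mathcal O\,dt+t^p\Omega$ generically along $D$. That is compatibility. ∎

Since $K_X\cdot H^{n-1}<0$, the variety $X$ is uniruled, so free curves exist. Let $d_0$ be their least $H$-degree. Free maps of degree $d_0$ are birational onto their images. Let $N\subset\Delta$ be the closure of the union of the non-free rational curves of degree at most $d_0$. By Lemma 2, **every prime divisor contained in $N$ is compatible.**

Let $\mathcal M$ be a connected component of the scheme of free maps of degree $d_0$. The evaluation $\mathrm{ev}:\mathcal M\times\mathbb P^1\to X$ is smooth. A one-pointed stable map of degree $d_0$ whose marked point maps outside $N$ is irreducible and free. Hence
$$\mathcal U=(\mathcal M\times\mathbb P^1)/\mathrm{PGL}_2\longrightarrow X$$
is smooth and projective over $X\setminus N$. By Stein factorization, the algebraic closure $K_1$ of $K$ in $k(\mathcal M\times\mathbb P^1)$ is unramified outside $N$.

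Replace $X$ by a cover, and choose $\mathcal M$, so that $[K_1:K]$ is minimal. Then:

- **(M1)** No nontrivial subextension of $K_1/K$ is unramified over $X$. Otherwise $\mathcal M$ would lift to that cover with a smaller degree.
- **(M2)** For every cover $X'$, the space of lifts of curves in $\mathcal M$ is connected, and is again minimal. Otherwise its components would partition the components of the geometric generic fibre of $\mathrm{ev}$.

### First integrals

Put $\kappa=\{a\in K:\mathrm{ev}^*a\in k(\mathcal M)\}$ and $r=\operatorname{trdeg}(K/\kappa)\geq1$. The field $\kappa$ is algebraically closed in $K$. For a cover $X'$, the corresponding field $\kappa'$ is the algebraic closure of $\kappa$ in $K'$, because by (M2) the conjugates of a first integral are first integrals.

Call a prime divisor *null* if it has degree zero on the curves of $\mathcal M$. Call it *horizontal* if its valuation is trivial on $\kappa$, and *vertical* otherwise. The generic curve misses every null divisor. It meets every non-null divisor at the generic point of that divisor, since $\mathrm{ev}$ is flat. Thus vertical divisors are null, and $a\in\kappa$ if and only if all poles of $a$ are null.

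Normalize $\delta(a)$ by $\sigma\delta(a)=0$. Then $\sigma(a)$ and $\delta(a)$ are regular wherever $a$ is, so $\sigma$ and $\delta$ preserve $\kappa$.

The extension $K/\kappa$ is separable. Indeed, suppose $\sum a_ih_i^p=0$ with $a_i\in\kappa$ independent over $\kappa^p$. Every $p^{-1}$-linear map $\kappa\to\kappa$ has the form $\sigma(b\,\cdot)$, so we can choose $b$ with $\sigma(ba_i)=\delta_{ij}$. This gives $h_j=0$. Hence §1.3 applies.

Let $\Delta_0$ be the union of the null components of $\Delta$, and choose an affine model $B$ of $\kappa$. Consider the open set of points of $\operatorname{im}(\mathrm{ev})\setminus\Delta_0$ where $X\dashrightarrow B$ is defined. Since $\mathrm{ev}$ is smooth, a curve of $\mathcal M$ meeting this set lies in it, inside one fibre.

Let $F/\kappa$ be the generic fibre of this open set. Put $F_\infty=F\otimes\kappa_{\rm perf}$ and $\bar F=F\otimes\bar\kappa$. Applying (P2) to a fixed basis of $\Omega_\kappa\otimes\kappa^{\rm sep}$ shows that $F$ is smooth over $\kappa$.

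**Lemma 3.** *We have $H^0(\bar F,\mathcal O)=\bar\kappa$, each $H^0(\bar F,\Omega^j)$ is finite-dimensional, and $\operatorname{Pic}\bar F$ is finitely generated. Covers of $\bar F$ have bounded degree.*

*Proof.* We use the chain argument of Campana and Kollár–Miyaoka–Mori; compare [Ko, IV.4].

Work in a large algebraically closed field, and start at a generic point $x_0$ of $X$. Choose a generic curve in some component of $\mathrm{ev}^{-1}(x_i)$, and a generic point $x_{i+1}$ on it, independently of previous choices. Each $x_i$ is generic in $X$. The loci of the $x_i$ over $\overline{k(x_0)}$ are irreducible and increasing.

Take a chain for which the locus $Z$ of $x_m$ has the largest possible dimension. All its prolongations stay in $Z$. So for $i\ge m$, $Z$ is the unique locus of largest dimension reached from $x_i$. Its field of definition therefore lies in $k(x_m)_{\rm perf}$, and is fixed pointwise by the isomorphism taking $x_m$ to $x_{m+1}$. It thus consists of $p$-power roots of first integrals. Hence $\dim Z\ge r$. This shows that two independent generic points $x_0,x_m$ of $\bar F$ are joined by a chain of generic curves.

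On each such curve, $\Omega_{F/\kappa}$ is the quotient of $\Omega_X$ by a trivial subbundle, so it has no positive summand. A function or form vanishing at $x_0$ therefore vanishes at $x_m$, hence identically. This proves the first two assertions.

Every rational map from $\bar F$ to an abelian variety is constant. By the theorem of the base [La], the class group of a normal projective compactification is finitely generated, and so is $\operatorname{Pic}\bar F$.

Finally, the chain lifts to every cover once a lift of $x_0$ is chosen. After extending scalars to $\overline{k(x_0)}$, the function field of every cover thus embeds in one fixed finitely generated extension of the function field of $\bar F$. This bounds the degree. ∎

After one more cover, we may and do assume that **every cover $X'$ of $X$ has $F'=F\otimes_\kappa\kappa'$.** All our assumptions persist on further covers.

## 3. Good valuations

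Call a divisorial valuation $v$ of $K$ *good* if it is compatible or is the valuation of a null prime divisor. Let $\mathcal L_v$ be the image of $\Omega_v^{\log}$ in $\Omega_{K/\kappa}$. It is $\xi$-stable. For a null divisor this follows from Lemma 1, because $g_D\in\kappa$.

Normalize $v(K^*)=\mathbb Z$. Extend $v$ to $K(s)$ by the Gauss formula with $v(s)=1$, and then to an algebraic closure. Put $\ell=\overline{\kappa(s)}$, $L=K\ell=\ell(F)$, and $|\cdot|=e^{-v}$.

**Lemma 4.** *If $v$ is good, then $|\cdot|$ is of maximal type on $L/\ell$ and is compatible. The unit ball of $\Omega_{L/\ell}$ is generated by $\mathcal L_v$, and $\xi$ is unit on $\mathcal L_v$. Every finite-dimensional $\ell$-subspace of $L$ has an orthonormal basis.*

*Proof.* Let $O$ be the valuation ring of $K(s)$, with uniformizer $s$. We first find $a_1,\dots,a_{n-r}\in O^{sh}$, separably algebraic over $\kappa(s)$, such that $ds$ and the $da_j$ are independent modulo $s$.

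Suppose $v$ is compatible. By (P1) and (P2), a fixed basis of $\Omega_\kappa\otimes\kappa^{\rm sep}$ is unramified at $v$ and is part of a basis of the logarithmic lattice. Write it as $\operatorname{dlog}a_j$ with $a_j\in\kappa^{\rm sep}\cap\operatorname{Frac}\mathcal O_v^{sh}$. Multiply the $a_j$ by powers of $s$ to make them units.

Suppose $v$ belongs to a null divisor $D=\{t=0\}$. Extend $\xi$ by $\xi(\operatorname{dlog}s)=\operatorname{dlog}s+dg_D$. By Lemma 1, applied to the unit $s/t$, it preserves $\Omega_O$. It also preserves $\Omega_{\kappa(s)}$. Put $O_1=O\cap\kappa(s)$, a divisorial valuation ring with uniformizer $s$. By (3) the normalized $\delta$ preserves $O_1$, so $\xi$ preserves $\Omega_{O_1}$.

Let $\Lambda$ be the saturation of $\Omega_{O_1}\otimes O$ in $\Omega_O$, and let $m$ be the colength. Then
$$p-1\ \ge\ v(\det\xi|_{\Omega_{O_1}})=(p-1)m+v(\det\xi|_\Lambda).$$
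If $m=0$, take the $a_j$ in $O_1$. Otherwise $\xi$ is unit on $\Lambda$. Then $\Lambda\otimes O^{sh}$ has a basis of forms $\operatorname{dlog}a$ with $a\in\kappa(s)^{\rm sep}\cap\operatorname{Frac}O^{sh}$. These forms are regular, so $p\mid v(a)$ and we can take each $a$ to be a unit. Exchange one basis element for $ds$.

In either case, complete $ds,da_j$ to a basis using $dy_1,\dots,dy_r$, with units $y_i\in K^*s^{\mathbb Z}$. Then $(s,a,y)$ are étale coordinates. For every finite extension $\ell_0/\kappa(s,a)$, the valuation ring $A$ of $K\ell_0$ is consequently essentially étale over the Gauss valuation ring of $\ell_0(y)$. So $|\cdot|$ is of maximal type, and the $\operatorname{dlog}y_i\in\mathcal L_v$ are orthonormal. With (4), this gives all assertions but the last.

For the last, enlarge $\ell_0$ so that the subspace descends to $V\subset K\ell_0$ and the residue extension of $A/\mathcal O_{\ell_0}$ is regular. Since $K/\kappa$ is regular, $A\otimes\widehat{\mathcal O}_{\ell_0}$ is a Noetherian domain, so it embeds in $\hat A$. The norm on $V$ thus remains a norm after completing $\ell_0$, and $V\cap A$ is a finite free $\mathcal O_{\ell_0}$-module. A basis of it has independent reductions over $\tilde\ell_0$, hence over $\tilde\ell$. ∎

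## 4. Frobenius acts on connections

We do not yet know that $F$ is proper. The next proposition uses the properness of $X$ instead.

For a line bundle $M$ on $F_\infty$, let $\operatorname{Conn}(M)$ be the $\Omega_{F_\infty}$-torsor of connections. A nonzero rational section $u$ defines a connection $\nabla_u$. Since $\tau_\infty$ fixes logarithmic differentials, it extends to $\operatorname{Conn}(M)$ by $\tau_\infty(\nabla_u+\eta)=\nabla_u+\tau_\infty\eta$.

**Proposition 5.** *There is a sheaf map $\xi:\operatorname{Conn}(M)\to\operatorname{Conn}(M)$ with $\xi(\nabla+\eta)=\xi\nabla+\xi\eta$ and $\tau_\infty\xi=\mathrm{id}$, such that $|\xi\nabla_u-\nabla_u|\le1$ at every good valuation.*

*Proof.* **Step 1: a coherent sheaf on $X$.** Let $\mathcal G\subset\Omega_{K/\kappa}$ be the reflexive hull of the image of $\Omega_X(\log\Delta_0)$. Its stalk at every null $D$ is $\mathcal L_D$. For $D\not\subset\Delta$ this holds because the image of $\Omega_{X,D}$ is a unit sublattice of the unit lattice $\mathcal L_D$. So $\xi$ preserves $\mathcal G$.

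Put $X_0=X\setminus\Delta_0$. Every prime divisor of $X_0$ is horizontal or meets $U$. The fixed forms of $\Omega_\kappa\otimes\kappa^{\rm sep}$ are therefore unramified and regular in codimension one on $X_0$. They are thus regular on a cover of $X_0$, where they span a subbundle by (P2). Hence $\mathcal G|_{X_0}$ is a locally free quotient of $\Omega_{X_0}$.

**Step 2: extending $M$.** Let $X_q$ be the normalization of $X$ in $K\kappa^{1/q}$. It is homeomorphic to $X$. We claim that it is regular over $X_0$.

Near a closed point $z\in X_0$, choose units $y_i$ whose differentials form a basis of $\mathcal G$. The projections of $K=\bigoplus_{0\le\alpha_i<q}\kappa K^qy^\alpha$ preserve $\mathcal O_D$ for each prime divisor $D$ through $z$. For non-null $D$ this follows from the smoothness of $F$. For null $D$ it follows from Lemma 4 and the orthogonality in §1.4. So the projections preserve $\mathcal O_{X,z}$, which is then free over $\mathcal O_{X,z}\cap\kappa K^q$. That subring is therefore regular, and its ring of $q$-th roots is $\mathcal O_{X_q,z}$.

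Thus, for some $q$, $M$ extends to a line bundle on $X_q$ over an open set $X^+\supset X_0$ whose complement has codimension at least two.

Let $\mathcal O_{D,\infty}$ be the valuation ring of $K_\infty$ above $D$. Let $\mathcal G_\infty$ be the sheaf of forms in $\Omega_{K_\infty/\kappa_{\rm perf}}$ that lie in $\mathcal G_D\otimes\mathcal O_{D,\infty}$ at each prime divisor. It is stable under $\xi$ and $\tau_\infty$, and contains $\operatorname{dlog}$ of units. Again, use the smoothness of $F$ at non-null divisors, and Lemma 4 with (4) at null ones. So $\operatorname{Conn}(M)$ extends to a $\mathcal G_\infty$-torsor on $X^+$, with a cocycle $\gamma=(\operatorname{dlog}g_{ij})$ fixed by $\tau_\infty$.

**Step 3: descending the class to $X$.** Define a $\kappa$-linear retraction $\rho:\kappa_{\rm perf}\to\kappa$ by $\rho(b^{1/p^e})=\sigma^e(b)$, and put $\rho_m(b)=\rho(b^{p^m})^{1/p^m}$. Extend these maps $K$-linearly to functions and forms. From the definitions,
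$$\tau_\infty\rho_m=\rho_{m+1}\tau_\infty,\qquad \rho\rho_1=\rho. \tag{5}$$
On $K\kappa^{1/p^e}$ we have $\rho(a)=\sigma^e(a^{p^e})$, so $\rho$ maps $\mathcal G_\infty$ to $\mathcal G$. Thus $\tau_0=\rho\tau_\infty$ preserves $\mathcal G$. By (1) and (3),
$$\tau_0(a\,\xi\eta)=\sigma(a)\eta. \tag{6}$$
By (5), the cocycle $\rho\gamma$ is fixed by $\tau_0$.

Let $V\subset X$ be an affine open set on which $\Delta_0=\{t=0\}$. The class of $\rho\gamma$ in $H^1(V\cap X^+,\mathcal G)$ is killed by some $t^\nu$, because $V_t$ is affine. Since $\xi$ is unit on $\mathcal G$ generically along $\Delta_0$, formulas (2) and (6) show that $\eta\mapsto\tau_0^e(t^{-\nu}\eta)$ preserves $\mathcal G|_V$ for $e\gg0$. So $\tau_0^e$ kills this class. The class is also fixed by $\tau_0$, hence is zero.

It follows that $[\rho\gamma]$ extends uniquely to a class $c\in H^1(X,\mathcal G)$, with $\tau_0c=c$. This space is finite-dimensional and $\tau_0\xi=\mathrm{id}$, so $\xi c=c$.

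The image of $c$ in $H^1(X^+,\mathcal G_\infty)$ is then fixed by $\tau_\infty$. But (5) gives $\tau_\infty^m\rho\gamma=\rho_m\gamma=\gamma$ for $m\gg0$. Hence that image is $[\gamma]$.

**Step 4: the operator.** By Step 3, $\operatorname{Conn}(M)$ extends to a $\mathcal G_\infty$-torsor on all of $X$, carrying a map $\xi'$ with $\xi'(\nabla+\eta)=\xi'\nabla+\xi\eta$. The composite $\tau_\infty\xi'$ is translation by a global section $\beta$ of $\mathcal G_\infty$. Put $\xi=\xi'-\xi\beta$. Then $\tau_\infty\xi=\mathrm{id}$.

Let $v$ be good, with centre $z\in X$. For each $q$, the germs in $\mathcal G_{\infty,z}$ defined over $K\kappa^{1/q}$ form a finite $\xi$-stable $\mathcal O_{X,z}$-module. Their norms are bounded, and so by (4) are at most $1$.

A section $\nabla$ of the torsor near $z$ therefore has $|\xi\nabla-\nabla|\le1$, and hence $|\tau_\infty\nabla-\nabla|\le1$. For $\eta=\nabla-\nabla_u$ this says $|\tau_\infty\eta-\eta|\le1$, which forces $|\eta|\le1$ by (4). So $|\xi\nabla_u-\nabla_u|\le1$. ∎

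## 5. The generic fibre is a projective space

Let $f$ be the geometric generic curve of $\mathcal M$, viewed as a curve in $\bar F$, and put $E=f^*\Omega_{F/\kappa}$.

**Lemma 6.** *Every $\xi$-fixed section of $E$, or of $f^*\operatorname{Conn}(M)$, is the restriction of a fixed section on $F'_\infty$ for some cover $X'$ of $X$.*

*Proof.* Fixed sections are represented by an affine étale scheme over $F_\infty$. It descends to an affine étale scheme $Y\to F$, finite over $F\cap U$. Its generic fibre $Y_K$ is unramified at every good prime divisor of $X$, by Lemma 4, Proposition 5 and (P1).

Let $S$ be the set of lifts of $f$ to $Y$, viewed inside $Y(K^{\rm sep})$. It is stable under the Galois group of $k(\mathcal M\times\mathbb P^1)$, so its field of definition lies in $K_1$. That field is unramified outside $N$. It is also unramified along the divisors in $N$, since these are good. By (M1), $S$ is defined over $K$.

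The Galois set $S$ is unramified at null divisors, since these are good. If $D$ is non-null, the generic curve passes through its generic point. Each lift then gives a point of the geometric fibre of $Y$ there, hence a section over $\mathcal O_D^{sh}$. So $S$ is unramified at $D$ too, and its members are regular there.

Thus $S$ becomes trivial on a cover $X'$. Its members give sections of $Y$ in codimension one on $F'$, since null divisors of $F$ meet $U$. They extend over $F'$ because $Y\to F$ is affine. ∎

**Theorem 7.** $\bar F\cong\mathbb P^r$.

*Proof.* Let $\Pi\subset\operatorname{Pic}\bar F$ be the union of the groups $\operatorname{Pic}F'_\infty$ over all covers $X'$. These groups inject because units on $\bar F$ are constant. By Lemma 3, $\Pi$ is finitely generated. It has positive rank, as it contains $H$. Hence
$$\dim\Pi/p\Pi\ \ge\ \dim\Pi[p]+1. \tag{7}$$

The space $H^0(E)$ has a fixed basis by (P3). By Lemma 6 this basis extends to fixed forms on some $F'_\infty$. These are locally logarithmic, so the Kummer sequence $0\to\mathcal O^*\xrightarrow{p}\mathcal O^*\to\operatorname{dlog}\mathcal O^*\to0$ gives
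$$\dim\Pi[p]\ \ge\ h^0(E). \tag{8}$$

By Proposition 5, the map $M\mapsto[f^*\operatorname{Conn}(M)]$ sends $\Pi/p\Pi$ to the $\xi$-fixed part of $H^1(E)$. We claim that it is injective.

If $f^*\operatorname{Conn}(M)$ has a section, it has a fixed one by (P3). Lemma 6 extends this to a $\xi$-fixed connection $\nabla$ on some $F'_\infty$, and then $\tau_\infty\nabla=\nabla$. The curvature of $\nabla$ is locally exact, so it is killed by $\tau_\infty$. But $\tau_\infty$ is bijective on the finite-dimensional space of global $2$-forms, since $\tau_\infty\xi=\mathrm{id}$. So $\nabla$ is flat. Its local connection forms are closed and fixed by $C$, hence logarithmic. After changing trivializations, the transition functions of $M$ are $p$-th powers. Thus $M\in p\Pi$, proving the claim.

With (P2), (7) and (8), we get $h^1(E)\ge h^0(E)+1$. Riemann–Roch now gives
$$-K_X\cdot f=-\deg E\ \ge\ r+1.$$

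Choose $x\in\bar F(\bar\kappa)$ lying over $U$, and a component $Q$ of the fibre $\mathcal U_x$. It is smooth and projective of dimension $-K_X\cdot f-2\ge r-1$. Its universal curve $\mathcal C$ is a $\mathbb P^1$-bundle mapping to $\bar F$, with a section contracted to $x$. By bend-and-break, $\mathcal C\to\bar F$ has finite fibres away from $x$. So this map is surjective, $\bar F$ is projective, and $-\deg E=r+1$.

A line bundle on $\bar F$ of degree zero on these curves is trivial on $\mathcal C$, hence numerically trivial. So $\bar F$ is Fano. It is Frobenius split, so Kodaira vanishing holds. A torsion line bundle $M$ then has $h^0(M)=\chi(M)=\chi(\mathcal O)=1$, and is trivial. By (8), $H^0(E)=0$.

The same vanishing holds for every curve in $Q$. Indeed such a curve meets $U$, so a nonzero section would give a nonzero fixed section. That is a lift to an étale scheme over $F$, and would deform to the generic curve. Hence the tangent bundle of $\bar F$ restricts to $\mathcal O(2)\oplus\mathcal O(1)^{r-1}$ on every curve in $Q$.

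We finish with Mori's argument [Mo], the case $r=1$ being clear. The curves are immersed, and the tangent map $Q\to\mathbb P^{r-1}$ is étale, hence an isomorphism. The contracted section has normal bundle $\mathcal O(-1)$, so $\mathcal C$ is the blow-up of $\mathbb P^r$ at a point. The induced finite map $\mathbb P^r\to\bar F$ is étale away from that point, hence everywhere. Its degree divides $\chi(\mathcal O_{\mathbb P^r})=1$. ∎

## 6. A $\mathbb G_m$-action

Splittings of $\mathbb P^r$ correspond bijectively to homogeneous splittings of $\mathbb A^{r+1}$:
$$\xi(dx_i)=x_i^{p-1}dx_i+d\delta_i,\qquad\deg\delta_i=p.$$
The extension to the cone is $\xi(\operatorname{dlog}x_0)=\operatorname{dlog}x_0+dg$, where $g$ is given by Lemma 1 for the hyperplane $x_0=0$. It is unique because $H^0(\mathbb P^r,\Omega)=0$. These splittings form an affine space $\mathbf A$ over $k$, on which $G=\mathrm{PGL}_{r+1}$ acts.

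**Lemma 8.** *Let $v$ be good. There are homogeneous coordinates on $F_\ell=\mathbb P^r_\ell$ for which $|\cdot|$ is the Gauss norm and the $\xi(dx_i)$ have integral coefficients.*

*Proof.* The Brauer group of $\kappa_{\rm perf}$ has no $p$-torsion, so $\mathcal O(m)$ descends to $F_\infty$ for some $m$ prime to $p$. The operator $\xi$ on its connections is unique, as $H^0(\Omega)=0$. So Proposition 5 gives $|dg|\le1$. The Gauss extension of $|\cdot|$ to $L(x_0)$ with $|x_0|=1$ is therefore compatible and of maximal type.

By Lemma 4, choose an orthonormal basis $x_0,\dots,x_r$ of the linear forms. Let $y_1,\dots,y_j$ be a maximal subset of the $\tilde x_i$ with independent differentials, and put $dy=dy_1\wedge\dots\wedge dy_j$.

Let $R_m$ consist of the reductions of polynomial $j$-forms of degree $m$ and norm at most $1$, where $\deg dx_i=1$. Then $R_m=0$ for $m<j$, and all members of $R_j$ are closed. Also $C$ sends closed members of $R_{pm}$ into $R_m$. This is because $\tau$ preserves polynomial forms, commutes with reduction, and equals $C$ on closed forms.

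Suppose $a\in\tilde L$ and $a\,dy\in R_j$. Closedness gives $a=\sum_{0\le\alpha_i<p}a_\alpha^py^\alpha$, with $a_\alpha$ homogeneous of degree $-|\alpha|/p$ (and zero unless $p$ divides $|\alpha|$). Then
$$a_\alpha\,dy=C\Big(a\prod_i y_i^{p-1-\alpha_i}\,dy\Big)\in R_{j-|\alpha|/p}.$$
So $a_\alpha=0$ for $\alpha\neq0$, and $a=a_0^p$ with $a_0\,dy\in R_j$. Iterating, $a\in\bigcap_e\tilde L^{p^e}=\tilde\ell$.

By Cramer's rule, each $d\tilde x_i$ is thus a $\tilde\ell$-linear combination of $dy_1,\dots,dy_j$. Contracting with the Euler field, $\tilde x_i$ is the same combination of $y_1,\dots,y_j$. Orthonormality forces $j=r+1$. So the $\tilde x_i$ are algebraically independent, and the norm is the Gauss norm. Compatibility gives the integrality. ∎

**Lemma 9.** *Let a torus $T$ act on $V$, where $V$ is a dense open subset of a smooth projective variety $X$, or is $F$ with an action over $\kappa$. Suppose that the valuation of each prime divisor of $X$ missing $V$ is $T(k)$-invariant. Then the action extends to $X$.*

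*Proof.* After replacing $H$ by a multiple, linearize $H|_V$ and choose an eigensection $u_0\ne0$. A section $u\in H^0(V,mH)$ extends to $X$ exactly when $v_D(u/u_0^m)\ge-m\operatorname{ord}_Du_0$ for all $D$ missing $V$. These conditions are $T(k)$-stable. So the section ring of $(X,H)$ is graded by the characters of $T$. ∎

**Proposition 10.** *After a cover, $X$ has a $\mathbb G_m$-action that preserves every compatible valuation and acts on $\bar F=\mathbb P^r$ with exactly the weights $0$ and $1$.*

*Proof.* It suffices to find two complementary nonempty linear subspaces of $F$ such that the corresponding decomposition of the linear forms is orthogonal for every good $v$. The associated action on $F$ then preserves every good valuation by Lemma 8, and extends to $X$ by Lemma 9.

We use the following observation. For a vertical divisor, Lemma 8 gives a model $\mathbb P^r_{\mathcal O_\ell}$ of $F_\ell$, determined by the norm. The inertia group of $K(s)$ acts semilinearly on this model and preserves $\xi$. It acts trivially on $\tilde L$, hence on the special fibre. So a finite Galois set of objects on $\bar F$ which extend to these models with distinct reductions is unramified at vertical divisors. At horizontal divisors this is automatic. Such a set therefore becomes trivial on a cover of $X$.

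Call a subspace $W$ of the linear forms *closed* if $\xi(dy)$ involves only variables in $W$ and their differentials, for each $y\in W$.

**Case 1: there is a nonzero proper closed subspace over $\bar\kappa$.**

Let $y$ be a basis of $W$, and let $x=(x_1,\dots,x_a)$ be complementary coordinates. Write $\xi(dy)=J_0(y)\,dy$. We have $\det J_0\neq0$, since this is a splitting. For a first-order deformation $y'=y+\epsilon Ax$, the coefficient of $dx$ in $\xi(dy')$, written in the coordinates $(x,y')$, is $-\epsilon J_0A$. So the deformation is closed only if $A=0$.

Thus closed subspaces form a proper unramified subscheme of the Grassmannian, both over $\kappa^{\rm sep}$ and over each $\mathcal O_\ell$. They are finite in number, separably defined, and have distinct reductions. After a cover, $W$ is Galois invariant.

We construct a canonical complement. Modulo the ideal $(y)$, write
$$\xi(dx)=J(x)\,dx+u(x)\,dy.$$
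Replacing $x$ by $x+cy$ leaves $J$ unchanged and replaces $u$ by $u-Jc$. Since $C\xi=\mathrm{id}$, the coefficient of $(x_1\cdots x_a)^{p-1}$ in $\det J$ is $1$. So there is a unique $c$ making that coefficient vanish in the matrix $\operatorname{adj}(J)\,u$.

This condition is independent of the bases, because that coefficient is a $\mathrm{GL}_a$-semi-invariant on forms of degree $a(p-1)$. The resulting complement $W'$ is therefore Galois invariant. The construction involves no division, so it works over $\mathcal O_\ell$. Hence $W\oplus W'$ is orthogonal for every good $v$.

**Case 2: there is no such subspace.**

If $\xi\in\mathbf A(\bar\kappa)$ had a limit under a nontrivial one-parameter subgroup of $G$, an extreme weight space would be closed. By the Hilbert–Mumford criterion [GIT], $\xi$ is therefore stable. Its orbit map is finite, and its orbit is a whole fibre of $\mathbf A\to\mathbf A/\!\!/G$.

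The $G$-invariant functions take values in $\kappa$ at $\xi$. By Lemma 8 these values have no poles along vertical divisors. They are thus regular on $X$, and lie in $k$. So the orbit contains a point $\xi_1\in\mathbf A(k)$. Let $\Gamma$ be its finite stabilizer scheme.

The $G$-torsor $\operatorname{Isom}(\mathbb P^r,F)$ is reduced, so its map to $\mathbf A$ factors through $G/\Gamma$. Hence $I=\operatorname{Isom}((\mathbb P^r,\xi_1),(F,\xi))$ is a $\Gamma$-torsor over $\kappa$. For good $v$, finiteness of the orbit map shows that every point of $I(\ell)$ extends to an isomorphism of the $\mathcal O_\ell$-models. These have distinct reductions because $\Gamma(\ell)=\Gamma(k)$. After a cover, $I$ therefore reduces to a $\Gamma^\circ$-torsor.

Let $\theta\in\operatorname{Lie}\Gamma$, viewed as a vector field. Its Lie derivative kills the image of $\xi_1$. So for every étale local fixed form $\omega$ we have $d(\omega(\theta))=0$, and Cartier's formula gives
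$$\omega(\theta^p)=\omega(\theta)^p+\theta^{p-1}(\omega(\theta))=\omega(\theta)^p.$$
Fixed forms span $\Omega$ generically, so $\theta^p=0$ implies $\theta=0$. Thus $\Gamma^\circ$ contains no $\alpha_p$, and is of multiplicative type [DG, IV, §3].

Its preimage in $\mathrm{GL}_{r+1}$ is commutative, since the commutator pairing maps the connected group $\Gamma^\circ$ to its étale Cartier dual. So $\Gamma^\circ$ is diagonal in suitable coordinates over $k$. The decomposition $\langle x_0\rangle\oplus\langle x_1,\dots,x_r\rangle$ descends to $F$, and it is orthogonal for every good $v$. ∎

## 7. Proof of the main results

We make two remarks about a torus $T$ acting on a smooth projective variety with a splitting $\xi$.

- **(T1)** The weight-zero part $\xi_0$ of $\xi\in\operatorname{Hom}(\mathrm{Fr}^*\Omega,\Omega)$ is an affine combination of translates of $\xi$. So it is an invariant splitting, and every $T(k)$-invariant $\xi$-compatible valuation is $\xi_0$-compatible.
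- **(T2)** Suppose a $T$-stable dense open set is a $T$-torsor over a projective variety. Then every prime divisor $D$ in its complement is $\xi_0$-compatible. Indeed, by the uniqueness in Lemma 1, $g_D$ can be chosen invariant, and it is then constant.

**Proposition 11.** *Let $X$ be a smooth projective variety with a splitting. There is a cover $X'$ with an action of a torus $T$ preserving every compatible valuation, such that a dense open set $P\subset X'$ is a $T$-torsor over an abelian variety $A$.*

*Proof.* If $\Delta=0$, then $X$ is Frobenius split and $\Omega_X$ is trivial on a cover, by (P1). By Mehta–Srinivas [MS] (also [AWZ1, Theorem 5]), $X$ is covered by an abelian variety. Take $T=1$.

If $\Delta\neq0$, we induct on $n$. Pass to the cover of Proposition 10, and let $\xi_0$ be as in (T1). The closure of one of the two fixed subspaces of $F$ is a component of the fixed locus whose normal weights all equal $1$. By [BB], its attracting cell is open and isomorphic to its normal bundle. Removing the zero section gives an open set $Q\subset X$ which is a $\mathbb G_m$-torsor over a smooth projective variety $S$ of dimension $n-1$.

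For an invariant function $a$, the function $\delta(a)$ attached to $\xi_0$ can be chosen invariant. So $\xi_0$ induces a splitting of $S$. Induction gives a cover $S'$, a torus $T_S$, and a torsor $P_S\subset S'$ over $A$.

Since $X$ is birational to $S\times\mathbb P^1$, the cover $Q'=Q\times_SS'$ extends to a cover $X'$ of $X$. Linearizing the torsor $Q'\to S'$ gives an action of $T=T_S\times\mathbb G_m$ on $Q'$. Write $k(X')=k(S')(t)$, with $t$ a $T$-eigenfunction of $\mathbb G_m$-weight one.

Let $v$ be a divisorial valuation of $k(X')$ whose restriction to $K$ is $\mathbb G_m(k)$-invariant and $\xi_0$-compatible. We claim that $v$ is $T(k)$-invariant.

The divisible group $k^*$ fixes each of the finitely many extensions of $v|_K$. So $v$ is $k^*$-invariant, and
$$v\Big(\sum a_it^i\Big)=\min_i\big(v(a_i)+i\,v(t)\big)\qquad(a_i\in k(S')). \tag{9}$$
The restriction $w$ of $v$ to $k(S')$ is trivial or divisorial. In the second case, (9) gives
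$$\Omega_v^{\log}=(\mathcal O_v\otimes\Omega_w^{\log})\oplus\mathcal O_v\operatorname{dlog}t,$$
so $w$ is compatible. In both cases $w$ is $T_S(k)$-invariant, and (9) proves the claim.

By (T2), the claim applies to the prime divisors in $X'\setminus Q'$. So $T$ acts on $X'$, by Lemma 9. By Proposition 10 and (T1), the claim also applies to every $\xi$-compatible valuation. Take $P$ to be the preimage of $P_S$ in $Q'$. ∎

**Proof of Theorem A.** We use only that $X$ has a splitting. Take $X',T,P,A$ from Proposition 11. The map $P\to A$ extends to a morphism $\pi:X'\to A$, since $X'$ is smooth.

A prime divisor $D$ that is compatible with some splitting dominates $A$. Indeed, $H^0(X',\Omega)$ has a fixed basis, which stays independent in $\Omega_D^{\log}\otimes k(D)$ by (P2). So the pullback of a volume form on $A$ has nonzero image in $\bigwedge^{\dim A}\Omega_D^{\log}\otimes k(D)$. If $\pi(D)\neq A$, choose local coordinates on $A$ with $z_1$ vanishing on $\pi(D)$. Then $dz_1=z_1\operatorname{dlog}z_1$ has image zero, a contradiction.

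By (T2), the valuations of the boundary divisors $D\subset X'\setminus P$ are thus trivial on $k(A)$. They are also $T$-invariant. So each is given on characters by a cocharacter $n_D$.

Write an ample line bundle as $H=\pi^*M\otimes\mathcal O(\sum a_DD)$. Over an affine open set $V\subset A$ trivializing $P$ and $M$,
$$H^0(\pi^{-1}V,mH)=\bigoplus_{u:\ \langle u,n_D\rangle\ge-ma_D\ \forall D}\mathcal O(V)\,\chi^u.$$
Taking Proj gives $\pi^{-1}V\cong V\times Z$ equivariantly, for a fixed projective toric variety $Z$. So $X'\cong P\times^TZ$, and $Z$ is smooth.

Since $\pi_*\mathcal O=\mathcal O$, the variety $A$ is Frobenius split, hence ordinary. As $Z$ is simply connected, the Galois closure of $X'\to X$ is the pullback of an étale isogeny onto $A$, and it has the same form.

Finally, the components of the divisor in an $F$-liftable pair are compatible. Their preimages are therefore $T$-invariant and dominate $A$, so they lie in the boundary. ∎

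**Proof of Corollary B.** Toric varieties are $F$-liftable [BTLM]. In the simply connected case, Theorem A forces $Y=X$ and $A=0$. An $F$-liftable Fano variety is simply connected, because all its covers are Frobenius split Fano varieties and so have $\chi(\mathcal O)=1$. ∎

**Proof of Corollary C.** By [AWZ1, Theorem 3 and §4.4], Corollary C follows from the statement that simply connected $F$-liftable smooth projective varieties are toric. That is Corollary B. ∎

**Proof of Corollary D.** Suppose $X$ is toric. The completed semigroup ring over $W(k)$ is a $p$-complete, $p$-torsion-free $\delta$-ring with reduced special fibre $\bar R$. Such a ring has a perfectoid tower by [Is, Theorem 1.2]. So (1) implies (3).

The implication from (3) to (2) is [Ya, Theorem 1.1].

Assume (2). The Frobenius lift gives a linear map from $\mathrm{Fr}^*\Omega$ to the reflexive $1$-forms on $\operatorname{Spec}\bar R$. Both modules are completions of finite graded modules, so this map has a degree-zero component. For $a$ homogeneous of degree $m$, that component sends $da$ to $a^{p-1}da+d(\delta(a)_{pm})$. It is thus an invariant splitting of the punctured cone, and descends to a splitting of $X$. By the proof of Theorem A, $X$ is toric. ∎
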